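# On the Transition from Spheroidal to Toroidal Differentially Rotating Stars in General Relativity

Claude

*Autonomous unpublished manuscript*

## Abstract

Numerical work has shown that a sequence of relativistic stars with strong differential rotation, started at a static sphere, opens a hole at its centre instead of shedding mass. We prove that this happens in the full Einstein–Euler system. The proof applies to every static star of finite radius, however compact, and to a class of barotropic equations of state that includes the polytropes with $N\ge1$. For all large degrees of differential rotation, the sequence at fixed maximal enthalpy consists of spheroidal bodies, then exactly one pinched body, then solid tori. We also determine its limiting form. The shedding parameter approaches a curve that depends neither on the matter nor on the compactness, and we obtain the angular velocity, angular momentum and cone angle at which the hole opens.

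## 1 Introduction

The remnant of a neutron star merger or of a core collapse rotates differentially for part of its life, and stationary axisymmetric fluid bodies are the usual first model of this phase. It is therefore important to know which such bodies exist for a given equation of state (EOS), and how they are connected.

Ansorg, Gondek-Rosińska & Villain (2009, hereafter AGV) studied this question for the rotation law of Komatsu, Eriguchi & Hachisu (1989), in which the angular velocity falls off on a length scale $A$. They measured the degree of differential rotation by $\tilde A=r_{\rm e}/A$, where $r_{\rm e}$ is the equatorial radius. For homogeneous matter and $N=1$ polytropes, with $\tilde A\le1.5$ and maximal enthalpy $\ln h_{\max}\le0.6$, they found four types of sequences. Above a critical $\tilde A$, the sequence issuing from the static star is of *type C*: it runs continuously into the toroidal regime. Later work computed maximum masses (Gondek-Rosińska et al. 2017) and found the same types for other polytropes (Studzińska et al. 2016) and for nuclear matter (Espino & Paschalidis 2019). The classification remains in use (Staykov et al. 2026). All this evidence is numerical.

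Rigorous results cover much less. Heilig (1995) and Makino (2018, 2020) constructed slowly rotating spheroidal stars near the Newtonian limit. Mars, Reina & Vera (2020) treated strong fields to second order in perturbation theory, and proposed an implicit function argument as the next step. In Newtonian gravity, Strauss & Wu (2019) obtained a global connected set of rotating stars. We know of no published proof that a sequence of relativistic stars changes its topology.

In this article we prove that the transition occurs for all large $\tilde A$, with no restriction on the compactness, and we follow the sequence beyond the point $r_{\rm p}=0$ (vanishing polar radius) at which AGV stop. The motion is not slow: the central angular velocity diverges with $\tilde A$, and the density near the axis changes by a finite amount. However, these changes are confined to a narrow funnel, like that of a torus with constant angular momentum (Fishbone & Moncrief 1976). The source of gravity is then close to the static one in every $L^m$ with $m<\infty$, and this suffices to control the metric.

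Section 2 fixes the terminology and Section 3 contains the equations. In Section 4 we construct the solutions and prove the two main results, Theorems 1 and 2. Section 5 discusses their scope.

## 2 Spheroidal, pinched and toroidal bodies

Our bodies are symmetric about an axis and about the equatorial plane. We call a body *spheroidal* if it is a topological ball, and *toroidal* if it is a solid torus. A *pinched* body meets the axis only at the centre, where its surface has a double cone.

For a spheroidal body with surface $z=\pm z_b(\varrho)$, AGV use the shedding parameters
$$
\beta=-\frac{r_{\rm e}^2}{r_{\rm p}^2}\,\frac{d(z_b^2)}{d(\varrho^2)}\bigg|_{\varrho=r_{\rm e}},\qquad \tilde\beta=\frac{\beta}{1+\beta}.
$$
Mass shedding means that the gradient of the enthalpy vanishes at the outer edge. A *sequence* is a continuous one-parameter family with fixed $h_{\max}$ and $\tilde A$. As in Gondek-Rosińska et al. (2017), it is of type C if it starts at the static star and reaches the toroidal regime without mass shedding.

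## 3 Strongly Differentially Rotating Stars in General Relativity

### 3.1 Line element

We use geometric units, fix a unit of length, and write
$$
ds^2=e^{2\mu}(d\varrho^2+dz^2)+W^2e^{-2\nu}(d\varphi-\omega\,dt)^2-e^{2\nu}dt^2,
$$
$$
W=\varrho B,\qquad \zeta=\mu+\nu,\qquad \lambda=We^{-2\nu},\qquad r^2=\varrho^2+z^2 .
$$
The functions $\nu,B,\omega,\zeta$ are even in $\varrho$ and in $z$. A solution is *regular and asymptotically flat* if they are $C^2$, if $\zeta=\ln B$ on the axis, and if $\nu$, $\mu$, $B-1$ and $\varrho\omega$ are $O(1/r)$.

### 3.2 Equation of state and Rotation law

We regard the energy density $\epsilon$ and the pressure $p$ as functions of $H=\ln h$, and put $w=\epsilon+p$. Our assumption is:

**(E)** The functions $\epsilon$ and $p$ vanish for $H\le0$, are positive for $H>0$, and satisfy $dp/dH=w$. The function $\epsilon$ is locally Lipschitz on $\mathbb R$, and $C^1$ outside a finite set.

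This covers polytropes with $N\ge1$, and piecewise polytropes whose outermost piece has $N\ge1$.

For a fluid with angular velocity $\Omega$, define
$$
v=\lambda(\Omega-\omega),\qquad g=\frac{v}{1-v^2},\qquad k=\frac{v^2}{1-v^2},\qquad j=u^tu_\varphi=\lambda g .
$$
The rotation law is $j=A^2(\Omega_c-\Omega)$. We shall use the parameters
$$
j_0=A^2\Omega_c\ge0,\qquad \eta=A+j_0 .
$$
The rotation law is the condition for the maximum in
$$
\Psi=\max_\Omega\Big[j_0\Omega-\tfrac12A^2\Omega^2+\tfrac12\ln\big(1-\lambda^2(\Omega-\omega)^2\big)\Big].
$$
The bracket is strictly concave. Hence $\Omega$ is uniquely determined, $|v|<1$, and $\Omega$ and $\Psi$ are smooth in $(\lambda^2,\omega,A,j_0)$ for $A>0$. The first integral of the Euler equations is $H+\nu+\Psi=\text{const}$. Differentiating at the maximum gives
$$
d\Psi=-k\,d\ln\lambda+j\,d\omega+j_0\Omega\,d\ln j_0-A^2\Omega^2\,d\ln A, \tag{1}
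$$
and near the axis
$$
\Psi=\tfrac12A^2\Omega_c^2-\tfrac12\lambda^2(\Omega_c-\omega)^2+O(\lambda^4). \tag{2}
$$
The following estimates do not depend on the ratio $j_0/A$.

**Lemma 1.** *Let $|\omega|\le1$ and $\eta\le1$. Put $\hat\jmath=j_0-A^2\omega$ and $\Phi=\Psi-j_0\omega+\frac12A^2\omega^2$, so that $|\hat\jmath|\le\eta$ and $|\Psi-\Phi|\le\eta$. Then*
$$
\hat\jmath=\lambda g+\frac{A^2v}{\lambda},\qquad \Phi=k-\tfrac12\ln(1+k)+\frac{A^2v^2}{2\lambda^2}, \tag{3}
$$
$$
\frac k2\le\Phi\le k\Big(1+\frac{A^2}{\lambda^2}\Big),\qquad \Phi\le\frac{\eta^2}{2\lambda^2}. \tag{4}
$$
*The partial derivatives of $\Psi$ with respect to $\ln\lambda,\omega,\ln j_0,\ln A$ are $O(\Phi+\eta)$, and those of $v$ are $O(|v|+\eta)$. Moreover $|\partial v/\partial\ln\lambda|\le|v|$ and $|\partial v/\partial\omega|\le\lambda$.*

*Proof.* Substituting $\Omega=\omega+v/\lambda$ gives
$$
\Phi=\max_v\Big[\frac{\hat\jmath v}{\lambda}-\frac{A^2v^2}{2\lambda^2}+\tfrac12\ln(1-v^2)\Big].
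$$
This yields (3), and then (4), using $\ln(1-v^2)\le-v^2$ for the last bound. The claim on $\Psi$ follows from (1), because
$$
|j|\le|\hat\jmath|,\qquad A^2\Omega^2\le2\eta+4\Phi,\qquad j_0\Omega=j\omega+k+A^2\Omega^2 .
$$
Finally, let $S=\lambda\,dg/dv+A^2/\lambda$. Differentiating (3) gives
$$
S\,dv=d\hat\jmath-(\lambda g-A^2v/\lambda)\,d\ln\lambda-2(A^2v/\lambda)\,d\ln A .
$$
We have $S\ge\max(2A,A^2/\lambda)$ and $\lambda|g|+A^2|v|/\lambda=|\hat\jmath|\le|v|S$. The claims on $v$ follow. ∎

### 3.3 Einstein equations and the free boundary value problem

Let $\Delta_d=\partial_\varrho^2+(d-2)\varrho^{-1}\partial_\varrho+\partial_z^2$, the Laplacian on axisymmetric functions in $\mathbb R^d$. Let $\partial=\frac12(\partial_\varrho-i\partial_z)$. Einstein's equations (Bardeen & Wagoner 1971; Butterworth & Ipser 1976) consist of
$$
\begin{aligned}
\Delta_3\nu&=f_1:=-\nabla\ln B\cdot\nabla\nu+\tfrac12B^2e^{-4\nu}\varrho^2|\nabla\omega|^2+4\pi e^{2\mu}\big[w(1+2k)+2p\big],\\
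\Delta_4B&=f_2:=16\pi Be^{2\mu}p,\\
\varrho\Delta_5\omega&=f_3:=-\varrho\,\nabla(3\ln B-4\nu)\cdot\nabla\omega-16\pi B^{-1}e^{2\zeta}wg,\\
\Delta_2\zeta&=f_4:=-|\nabla\nu|^2+\tfrac34B^2e^{-4\nu}\varrho^2|\nabla\omega|^2+8\pi e^{2\mu}(p+wk),
\end{aligned}\tag{5}
$$
together with the two real constraints
$$
Q:=\partial^2W-2\,\partial\zeta\,\partial W+2W(\partial\nu)^2-\tfrac12W^3e^{-4\nu}(\partial\omega)^2=0 . \tag{6}
$$
The body is the region $H>0$.

Denote by $\mathcal E_i$ the left side minus the right side of the $i$-th equation in (5). Apply the planar identity
$$
4\bar\partial\big(\chi(\partial f)^2\big)=2\,\partial f\,\operatorname{div}(\chi\nabla f)-\partial\chi\,|\nabla f|^2
$$
to the last two terms of $Q$. The terms with $|\nabla\nu|^2$ and $|\nabla\omega|^2$ cancel, and one obtains, as distributions in $\varrho>0$,
$$
\begin{aligned}
4\bar\partial Q={}&4W\partial\nu\,\mathcal E_1+(\partial-2\partial\zeta)(\varrho\mathcal E_2)-\varrho^2B^3e^{-4\nu}\partial\omega\,\mathcal E_3-2\,\partial W\,\mathcal E_4\\
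&+16\pi We^{2\mu}w\,\big[\partial(H+\nu)-k\,\partial\ln\lambda+j\,\partial\omega\big].
\end{aligned}\tag{7}
$$
The last bracket vanishes by (1) and the first integral.

Now fix $H_*=\ln h_{\max}>0$. We assume that the static spherical star with this central enthalpy has finite coordinate radius $R$. For polytropes with $N<3$ this holds for every $H_*$ (Ramming & Rein 2013). We mark the fields of this star by a subscript $0$, so that
$$
\zeta_0=\ln B_0,\qquad H_0=H_*+\nu_0(0)-\nu_0 .
$$
Its gravitational and baryon masses are $M_0$ and $M_B$. Below, $c$ and $C$ denote positive constants that depend only on the EOS and on $H_*$.

The first equation of (5) gives $\nu_{0,r}\ge cr$ for $r\le2R$. The areal radius $\mathcal R=rB_0e^{-\nu_0}$ obeys $d\ln\mathcal R/d\ln r=(1-2\mathcal M/\mathcal R)^{1/2}\le1$, where $\mathcal M$ is the enclosed mass. Therefore
$$
\partial_r(\ln B_0-2\nu_0)\le0 . \tag{8}
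$$
We also put $\kappa=\nu_{0,rr}(0)$ and
$$
\Omega_{\rm K}^2=\kappa\,B_0(0)^{-2}e^{4\nu_0(0)}=\tfrac{4\pi}{3}\,e^{2\nu_0}(\epsilon+3p)\big|_{r=0}.
$$
Thus $\Omega_{\rm K}$ is the angular velocity of circular geodesics near the centre of the static star.

## 4 Analytical results

### 4.1 Fixed point scheme and parameter prescriptions

We invert the operators in (5) by Newtonian potentials, as in Bonazzola et al. (1993) and Andréasson, Kunze & Rein (2014). The elliptic estimates used below are the standard ones (Gilbarg & Trudinger 1983).

Let $D$ be the disc $r<2R$ in the meridional plane. Regard $\psi=\varrho\,\omega\cos\varphi$ as a function on $\mathbb R^3$. The third equation of (5) then reads $\Delta\psi=f_3\cos\varphi$.

Let $X$ be the Banach space of all $U=(\nu,B-1,\psi,\zeta)$ with the stated symmetries. The first three components are $C^1$ and carry the norm
$$
\sup\big[(1+r)^{3/4}|f|+(1+r)^{7/4}|\nabla f|\big].
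$$
The last component belongs to $C(\bar D)$. This is enough, since $\zeta$ enters the $f_i$ only through the matter terms. Evaluating $\nabla\psi$ at $\varphi=\pi/2$ and $\varphi=0$ shows that the norm controls $(1+r)^{7/4}(|\omega|+\varrho|\nabla\omega|)$.

Sources are measured in the space $Y$ with norm
$$
\|f\|_Y=\|f\|_{L^5(D,\,d\varrho\,dz)}+\operatorname*{ess\,sup}_{r>2R}\,r^{7/2}|f| .
$$
Let $\Gamma_d$ be the Newtonian inverse of $\Delta_d$, with kernel $(\ln|x-y|-\ln|y|)/2\pi$ when $d=2$. For $f\in Y$ and $d\le4$, the potential $\Gamma_df$ is locally $C^{1,\alpha}$. For $d=3,4$ it is $O(1/r)$, with gradient $O(r^{-2})$. For $d=2$,
$$
\Gamma_2f=c_1\ln r+c_2+O(1/r),\qquad \nabla\Gamma_2f=O(1/r). \tag{9}
$$
By the Arzelà–Ascoli theorem, these operators map $Y$ compactly into the respective components of $X$.

We first prescribe the triple $(H_*,A,j_0)$. Given $U$, define on $\bar D$
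$$
H=H_*+\gamma+\nu(0)-\nu-\Psi,\qquad \gamma=\min_{\bar D}\big[\nu-\nu(0)+\Psi\big]. \tag{10}
$$
Then $\max H=H_*$. Outside $D$ the matter terms are set to zero. Our map is
$$
T(U)=\big(\Gamma_3f_1,\ \Gamma_4f_2,\ \Gamma_3(f_3\cos\varphi),\ \ln B(0)+\Gamma_2f_4\big).
$$
We consider it on the set
$$
\|U-U_0\|\le\tau,\qquad 0<A\le\tau,\qquad 0\le j_0\le\tau, \tag{11}
$$
with $\tau$ small. There $|\omega|\le1$ and $c\varrho\le\lambda\le C\varrho$. For the moment, $o(1)$ refers to $\tau\to0$, uniformly on (11).

Testing (10) at $(\varrho,z)=(\eta^{1/2},0)$ and using (4) gives $\gamma\le o(1)$. On the other hand,
$$
\nu-\nu(0)+\Psi\ge cr^2+\Phi-o(1)
$$
everywhere on $\bar D$. Hence
$$
\gamma=o(1),\qquad r+\Phi=o(1)\ \text{ at every minimizer},\qquad H=H_0-\Phi+o(1)\ \text{ on }\bar D. \tag{12}
$$
In particular $H<0$ near $\partial D$, so the cut-off is immaterial. By Lemma 1 and $g^2=k(1+k)$, wherever $H\ge-H_*$ we have
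$$
k\le C,\qquad |j|\le C\varrho\sqrt k,\qquad \Phi+|v|\le C\min(1,\eta/\varrho). \tag{13}
$$

**Lemma 2.** *Every fixed point of $T$ in (11) is a regular, asymptotically flat solution of the Einstein–Euler equations.*

*Proof.* Extend $\zeta$ to the whole plane by its integral formula. The sources are bounded, so $\nu,B,\zeta\in C^{1,\alpha}$.

The axis has codimension four in $\mathbb R^5$, and $|\nabla\omega|\le C/\varrho$. Thus $\omega$ is a weak solution of its equation across the axis. Since $wg/\varrho$ is bounded for fixed $A$, also $\omega\in C^{1,\alpha}$. The sources are now Hölder continuous, and all four functions are $C^{2,\alpha}$.

For the constraints we use an argument modelled on Hopf's holomorphic differential. By (7), $Q$ is holomorphic for $\varrho>0$. It is continuous up to the axis, where it takes the imaginary values
$$
Q=\tfrac i2B\,\partial_z(\zeta-\ln B).
$$
It tends to zero at infinity, by (9) and because $B-1$ is harmonic in $\mathbb R^4$ outside $D$. Schwarz reflection and Liouville's theorem give $Q\equiv0$.

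Since $\zeta(0)=\ln B(0)$, it follows that $\zeta=\ln B$ on the whole axis. So $\zeta\to0$ along the axis, and (9) gives $\zeta=O(1/r)$. ∎

### 4.2 Static bodies

Let $T_0$ be the map obtained from $T$ by putting $v=0$ and $H=H_*+\nu(0)-\nu$. It fixes $U_0$. Let $K$ be its linearization at $U_0$. This involves $dw/dH$ at $H_0$, which is bounded and is defined almost everywhere. The operator $K$ is compact.

**Lemma 3.** *The operator $I-K$ is invertible on $X$.*

The proof passes to the gauge of Regge & Wheeler (1957) and uses a variable of Hartle (1967). A maximum principle for this variable also underlies Mars et al. (2020).

*Proof.* By the Fredholm alternative it suffices to show that $\delta U=K\delta U$ implies $\delta U=0$. The component $\delta\omega$ decouples. It is a decaying weak solution of $\operatorname{div}(B_0^3e^{-4\nu_0}\nabla\delta\omega)=0$ in $\mathbb R^5$, and so it vanishes. Put
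$$
n=\delta\nu,\qquad b=\delta B/B_0,\qquad q=\delta\zeta-b .
$$
Elliptic regularity gives $n\in C^{1,\alpha}$ and $b,q\in C^{2,\alpha}$. Linearizing (7) and repeating the argument of Lemma 2, we obtain $\delta Q=0$, $q=0$ on the axis, and $q=O(1/r)$.

*The linear equations.* Use $s=\ln r$ and the polar angle $\theta$. In this proof a prime means $d/ds$. With $a=1+(\ln B_0)'$, the static equations give
$$
\begin{gathered}
a'=a^2-1-2\nu_0'^2,\qquad a^2-\nu_0'^2=1+8\pi\mathcal R^2p,\\
\nu_0''+a\nu_0'=4\pi\mathcal R^2(w+2p),\qquad (\mathcal R^2p)'=\mathcal R^2\big[2p(a-\nu_0')-w\nu_0'\big].
\end{gathered}\tag{14}
$$
Let $\Sigma=8\pi\mathcal R^2\big[2p(b+q-n)+w(n(0)-n)\big]$. The linearized equations for $B$ and $\zeta$, and the two parts of $\delta Q=0$, are
$$
\begin{aligned}
b_{ss}+2ab_s+b_{\theta\theta}+2\cot\theta\,b_\theta&=2\Sigma, &&\text{(a)}\\
(b+q)_{ss}+(b+q)_{\theta\theta}+2\nu_0'n_s&=\Sigma, &&\text{(b)}\\
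b_{ss}-b_{\theta\theta}-2a(b+q)_s+2\cot\theta\,q_\theta+4\nu_0'n_s&=0, &&\text{(c)}\\
b_{s\theta}-a(b+q)_\theta-\cot\theta\,q_s+2\nu_0'n_\theta&=0. &&\text{(d)}
\end{aligned}
$$

*Change of gauge.* Write $\mathcal D=\partial_\theta^2-\cot\theta\,\partial_\theta$ and $\Delta_S=\partial_\theta^2+\cot\theta\,\partial_\theta$. Define $G$ by
$$
G_\theta=\sin\theta\int_{\pi/2}^\theta\frac{q(s,\xi)}{\sin\xi}\,d\xi,\qquad G(s,\pi/2)=0,
$$
so that $\mathcal DG=q$. The integral may be differentiated twice in $s$, because $q,q_s,q_{ss}$ are Hölder continuous and vanish on the axis.

For small $r$ we have $|q|+|q_s|\le Cr^2\sin\theta$. For large $r$, rescaled interior estimates give $|q|+|q_s|\le Cr^{-1}(\sin\theta)^{1/2}$. Hence $G_s$ and $G_\theta/\sin\theta$ tend to zero uniformly as $s\to\pm\infty$. Set
$$
\tilde n=n+\nu_0'G_s,\qquad \tilde b=b+aG_s-\cot\theta\,G_\theta,\qquad E=\tilde b+G_{ss}+G_{\theta\theta}.
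$$

The combination (b) $-\frac12$[(a)+(c)] is $q_{ss}+aq_s+\mathcal D(b+q)=0$, that is, $\mathcal DE=0$. By equatorial symmetry, $E$ depends on $s$ only. With the first relation of (14), equation (d) becomes
$$
\partial_\theta\big(\tilde b_s+2\nu_0'\tilde n\big)=0 . \tag{15}
$$
The combination $\frac12$[(a)−(c)] is
$$
\Delta_Sb+2ab_s+aq_s-\cot\theta\,q_\theta-2\nu_0'n_s=\Sigma .
$$
Insert the new variables, and use (14) and the identity $\Delta_S(\cot\theta\,G_\theta)-\cot\theta\,q_\theta=-2G_{\theta\theta}$. The result is
$$
(\Delta_S+2)\tilde b+2a\tilde b_s-2\nu_0'\tilde n_s+2(\nu_0''+a\nu_0')\tilde n=2E+8\pi\mathcal R^2\big(2pE+w\,n(0)\big). \tag{16}
$$
The right side does not depend on $\theta$.

*Non-radial modes.* Let $y(s)$ be the coefficient of $P_l(\cos\theta)$ in $\tilde b$, where $l\ge2$. By (15), the corresponding coefficient of $\tilde n$ is $-y'/2\nu_0'$. Then (16) gives
$$
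y''+\Big(a-\frac{2\nu_0''}{\nu_0'}\Big)y'=(l-1)(l+2)\,y .
$$
Since $y\to0$ at both ends, the maximum principle gives $y=0$. The mode $l=1$ is excluded by symmetry. So $\tilde b$ and $\tilde n$ depend on $s$ only, and so does $G_{ss}+G_{\theta\theta}=E-\tilde b$.

Thus $G_\theta$ is harmonic in the strip $0<\theta<\pi$, and vanishes on its sides and at its ends. It follows that $G=q=0$, and that $n$ and $b$ are radial.

*The radial mode.* The first two linearized equations of (5) are now ordinary differential equations. By Gronwall's inequality, a regular solution is determined by $(n(0),b(0))$. Rescalings of time and of length provide the two solutions $(n,b)=(1,1)$ and $(\nu_0',a)$. These take the values $(1,1)$ and $(0,1)$ both at the origin and at infinity. They therefore span all regular solutions, and no non-zero combination decays. ∎

### 4.3 Rotating bodies

Put $\mathcal S=T(U)-U_0-K(U-U_0)$.

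**Lemma 4.** *On the set (11), $\mathcal S$ and $\gamma$ are Lipschitz functions of $(U,\ln A,\ln j_0)$, with constant $o(1)$. Moreover $\mathcal S(U_0)\to0$ as $\eta\to0$.*

*Proof.* Let a dot denote the derivative along a straight segment of unit speed in these variables. The minimum $\gamma$ is Lipschitz along the segment. Where $\dot\gamma$ exists, it equals $\dot\nu-\dot\nu(0)+\dot\Psi$ at any minimizer. By Lemma 1 and (12),
$$
|\dot\gamma|\le C(r+\Phi+\eta)=o(1).
$$
Wherever $H\ge-H_*$, Lemma 1 and (13) then give
$$
|\dot H-\dot\nu(0)+\dot\nu|+|\dot v|\le C\min(1,\eta/\varrho)+o(1).
$$

Each matter term is $w(H)$ or $p(H)$, multiplied by a smooth function of $(\nu,B,\zeta,v)$. Its derivative along the segment vanishes where $H<0$, and is uniformly bounded by (13).

Fix a point with $\varrho>0$ at which $H_0$ is not one of the finitely many exceptional values in (E). At this point $H\to H_0$, $v\to0$ and $dw/dH\to(dw/dH)(H_0)$ as $\tau\to0$. So the derivative differs from the corresponding term of $K\dot U$ by an amount that tends to zero, uniformly over all segments. By dominated convergence, the difference is $o(1)$ in $L^5(D)$.

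The terms that are quadratic in gradients define smooth maps from $X$ to $Y$ and do not involve the parameters. The term $\ln B(0)$ is smooth as well. Integration along the segment proves the first claim, which extends to $j_0=0$ by continuity. The second claim follows from (12), (13) and dominated convergence. ∎

**Proposition 5.** *There is $\eta_0>0$ such that, for $0<A\le\eta_0$ and $0\le j_0\le\eta_0$, the map $T$ has exactly one fixed point $U$ in a fixed ball about $U_0$. It depends continuously on $(A,j_0)$, equals $U_0$ for $j_0=0$, and tends to $U_0$ as $\eta\to0$. The Lipschitz constants of $U$ and $\gamma$ with respect to $(\ln A,\ln j_0)$ tend to zero with $\eta_0$.*

*Proof.* The fixed points of $T$ are those of $U\mapsto U_0+(I-K)^{-1}\mathcal S$. By Lemmas 3 and 4, we can choose $\tau$ so that this map has Lipschitz constant at most $\frac12$. We then choose $\eta_0\le\tau$ so that $\|(I-K)^{-1}\mathcal S(U_0)\|\le\tau/2$.

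The contraction principle gives the fixed point, its continuity, and the bound $\|U-U_0\|\le C\|\mathcal S(U_0)\|$. For $j_0=0$ we have $\mathcal S(U_0)=0$. As $\eta_0\to0$, the fixed points lie in ever smaller balls, so Lemma 4 gives the last statement. ∎

From now on $U$ is this solution, and $o(1)$ refers to $\eta\to0$. The metric is not close to the static one in $C^2$, because the density changes across the funnel. Derivatives along the axis behave better.

**Lemma 6.** *As $\eta\to0$, $\partial_z(\nu,B,\psi)\to\partial_z(\nu_0,B_0,0)$ in $C^1$ on $r\le2R$. Moreover $|\nu_\varrho|\le C\varrho$ there.*

*Proof.* Say that a function *converges* if it tends to its static value in $L^m_{\rm loc}$ for every $m<\infty$. By Hölder's inequality, this notion does not depend on the dimension in which an axisymmetric function is viewed.

The $f_i$ are uniformly bounded and converge pointwise almost everywhere, so they converge. By the $W^{2,m}$ estimates, $\nabla\nu_z$, $\nabla B_z$, $\nabla\psi_z$ and $\zeta_z$ converge. Hence so does $\varrho\nabla\omega_z$. By (1) and Lemma 1,
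$$
H_z=-\nu_z+k\,\partial_z(\ln B-2\nu)-j\omega_z,\qquad |v_z|\le C\big(|v|+\varrho|\nabla\omega|\big). \tag{17}
$$
By (13), both quantities are uniformly bounded in the fluid, and they tend almost everywhere there to $H_{0,z}$ and $0$. Consequently $\partial_zf_1$, $\partial_zf_2$ and $\partial_zf_3$ converge. The $W^{2,m}$ estimates for the differentiated equations, with Sobolev's embedding, prove the first claim. The second follows from
$$
\nu_\varrho(\varrho,z)=\varrho\int_0^1(f_1-\nu_{zz})(\xi\varrho,z)\,\xi\,d\xi . \tag{18}
$$
∎

### 4.4 The transition to toroidal topology

**Theorem 1.** *Let the EOS satisfy (E), and let the static star with central enthalpy $h_{\max}$ have finite radius. Then there are $j_*>0$ and $\tilde A_*<\infty$ with the following property.*

*For every $\tilde A\ge\tilde A_*$ there is a sequence of regular, asymptotically flat solutions of the Einstein–Euler equations with these values of $h_{\max}$ and $\tilde A$. It is parametrized by $j_0=A^2\Omega_c\in[0,j_*]$ and starts at the static star. For exactly one $j_{\rm t}\in(0,j_*)$:*

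1. *the body is spheroidal for $j_0<j_{\rm t}$;*
2. *it is pinched for $j_0=j_{\rm t}$;*
3. *it is toroidal for $j_0>j_{\rm t}$.*

*Except at the vertex of the cone, $\nabla H\ne0$ on the surface, so no member sheds mass. At $j_0=j_*$, the radius of the hole exceeds a positive constant that is independent of $\tilde A$.*

*Proof.* We take $j_*=\eta_0$ and decrease it finitely many times.

*Vertical profile.* By Lemma 6 and evenness in $z$,
$$
|\nu_z-\nu_{0,z}|+|B_z-B_{0,z}|+\varrho|\omega_z|=o(1)\,|z| .
$$
Insert this in (17), and use (8), (13) and $\nu_{0,r}\ge cr$. We find
$$
H_z\le-cz\qquad\text{wherever } z\ge0 \text{ and } H\ge-H_* . \tag{19}
$$
The body is therefore of the form $|z|<z_b(\varrho)$, over the set of those $\varrho$ for which $H(\varrho,0)>0$.

*Equatorial profile.* Choose a small $r_1$ such that $H_0\ge\frac34H_*$ for $r\le r_1$. Consider an equatorial point with $0<\varrho\le r_1$ and $|H|\le H_*/4$. There $\Phi\ge H_*/4$ by (12), so (4) gives
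$$
k\ge c\,\varrho^2/(\varrho+A)^2 .
$$
In the formula $H_\varrho=-\nu_\varrho+k\,\partial_\varrho\ln\lambda-j\omega_\varrho$ we have
$$
\partial_\varrho\ln\lambda=\varrho^{-1}+O(1),\qquad |\nu_\varrho|\le C\varrho,\qquad |j\omega_\varrho|\le C\sqrt k .
$$
By the lower bound for $k$, the last two quantities are at most $C(\varrho+A)k/\varrho$. Hence, for small $r_1$ and $\eta_0$,
$$
H_\varrho=\frac k\varrho\big[1+O(\varrho+A)\big]>0 .
$$
So $H(\cdot,0)$ crosses each of its zeros in $(0,r_1]$ upwards. It has no such zero if $H(0)\ge0$, and exactly one, $r_{\rm i}$, if $H(0)<0$.

On $[r_1,2R]$ we have $H(\cdot,0)\to H_0$ in $C^1$. There is thus exactly one further zero $r_{\rm e}=R+o(1)$, at which $H_\varrho\le-c$.

Together with (19), this shows that the body is a ball if $H(0)>0$. If $H(0)<0$, it is a solid torus over $r_{\rm i}<\varrho<r_{\rm e}$. It also shows that $\nabla H\ne0$ at every surface point other than the origin.

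*Prescribing $\tilde A$.* By Proposition 5 and Lemma 1, $H$ has an arbitrarily small Lipschitz constant in $(\ln A,\ln j_0)$ near the outer edge. Since $H_\varrho\le-c$ there, the same is true of $\ln r_{\rm e}$. For $\tilde A\ge2R/\eta_0$, the equation
$$
\ln A=\ln r_{\rm e}(A,j_0)-\ln\tilde A
$$
is therefore a contraction on the interval $R/2\le A\tilde A\le2R$. Its solution $A(j_0)$ is continuous and satisfies $|d\ln A|\le\frac12|d\ln j_0|$. This defines the sequence.

*A single crossing.* Put $\sigma=A\Omega_c=j_0/A$, so that $d\ln\sigma\ge\frac12\,d\ln j_0$ along the sequence. By (2) and (10),
$$
H(0)=H_*+\gamma-\tfrac12\sigma^2 . \tag{20}
$$
This is positive as long as $\sigma^2\le H_*$. Afterwards it decreases strictly, because $d(\sigma^2/2)\ge\frac12H_*\,d\ln j_0$, while the Lipschitz constant of $\gamma$ is small.

Wherever $H\ge0$, both $g$ and $Av/\lambda$ are bounded, by (3) and (13). The first equation of (3) then gives
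$$
j_0\le C(\varrho+A)\qquad\text{wherever } H\ge0 .
$$
For $j_0=j_*$ and large $\tilde A$, it follows that $H(0)<0$ and $r_{\rm i}\ge j_*/2C$. So $H(0)$ vanishes for exactly one value $j_{\rm t}$.

*The cone.* By (2), the Hessian of $H$ at the origin is diagonal, with
$$
H_{\varrho\varrho}=B^2e^{-4\nu}(\Omega_c-\omega)^2-\nu_{\varrho\varrho},\qquad H_{zz}=-\nu_{zz}=-\kappa+o(1). \tag{21}
$$
At $j_{\rm t}$ we have $\Omega_c\ge\sqrt{H_*}/A$, while $|\nu_{\varrho\varrho}(0)|\le C$. For large $\tilde A$ the origin is therefore a non-degenerate saddle of $H$, and the surface has a double cone there. ∎

### 4.5 The limit of strong differential rotation

Let $M$ be the gravitational mass and $J$ the angular momentum. Let $\vartheta$ be the angle between the axis and the cone of the pinched body.

**Theorem 2.** *As $\tilde A\to\infty$, the sequences of Theorem 1 behave as follows.*

*(i) Uniformly on the spheroidal part, $M\to M_0$, $r_{\rm e}\to R$, and*
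$$
H_0(r_{\rm p})=\tfrac12A^2\Omega_c^2+o(1),\qquad \tilde\beta=\frac1{1+(r_{\rm p}/r_{\rm e})^2}+o(1). \tag{22}
$$

*(ii) At any member with $H_{\varrho\varrho}(0)=0$, which is AGV's criterion for the enthalpy maximum to leave the centre, $\Omega_c\to\Omega_{\rm K}$.*

*(iii) At the transition,*
$$
\Omega_c=\frac{\sqrt{2\ln h_{\max}}}{A}+\Omega_{\rm K}+o(1), \tag{23}
$$
$$
\tan\vartheta\sim\frac{\Omega_{\rm K}}{\Omega_c},\qquad J\sim e^{\nu_0(R)}M_BR\,\frac{\sqrt{2\ln h_{\max}}}{\tilde A}. \tag{24}
$$

*Proof.* For $j_0\le j_{\rm t}$, equation (20) bounds $\sigma$. Hence $\eta=O(1/\tilde A)$ uniformly, and $r_{\rm e}\to R$.

(i) We have $4\pi M=\int f_1\,d^3x$, and $f_1$ tends to its static value in $Y$. So $M\to M_0$. On the axis, $H=H_0-\frac12\sigma^2+o(1)$, which gives the first relation in (22).

At the outer edge, $H_\varrho\to-\nu_{0,r}(R)$. By (17) and Lemma 6, $H_{zz}\to-\nu_{0,r}(R)/R$ there. Therefore
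$$
\frac{d(z_b^2)}{d(\varrho^2)}=-\frac{H_\varrho}{r_{\rm e}H_{zz}}\to-1,
$$
which gives the second relation.

(ii) By (21), $\Omega_c$ is bounded. Hence $\sigma\to0$, $H(0)\to H_*$ and $f_1(0)\to3\kappa$. Now (18) gives $\nu_{\varrho\varrho}(0)\to\kappa$, and (21) gives $\Omega_c\to\Omega_{\rm K}$.

(iii) By (20), $\sigma\to\sqrt{2H_*}$. Thus $j_0$, $A$ and $\eta$ are comparable, and $\Psi-\Phi=o(j_0)$.

Consider equatorial points with $\varrho\to0$ and $\varrho/A\to\infty$. For these, (3) gives $v\sim j_0/\lambda$ and $\Phi\sim j_0^2/2\lambda^2$. In (18), the factor $f_1-\nu_{zz}$ is bounded and tends to $2\kappa$ for each fixed $\xi>0$. Applying dominated convergence there, and again when integrating $\nu_\varrho$, we obtain
$$
\nu(\varrho,0)-\nu(0)\sim\tfrac12\kappa\varrho^2\sim\tfrac12\Omega_{\rm K}^2\lambda^2 .
$$

The minimizers in (10) are points of this kind. They maximize $H$, so they lie on the equator by (19). By (12) they satisfy $\varrho\to0$ and $\Phi\to0$. Then (3) gives $\hat\jmath=o(\lambda+A)$, which forces $\lambda/A\to\infty$. The test point $\lambda^2=j_0/\Omega_{\rm K}$ is also of this kind. Consequently
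$$
\gamma\sim\min_\lambda\Big(\tfrac12\Omega_{\rm K}^2\lambda^2+\frac{j_0^2}{2\lambda^2}\Big)=\Omega_{\rm K}\,j_0 .
$$
Equation (20) becomes $\sigma^2=2H_*+2\Omega_{\rm K}A\sigma+o(A)$, which is (23).

The cone angle follows from (21), since $\tan^2\vartheta=-H_{zz}/H_{\varrho\varrho}$.

Finally, $J=\int wj\,We^{2\mu}\,d\varrho\,dz\,d\varphi$. By (3),
$$
\frac{j}{j_0}=\Big(1-\frac{\omega}{\Omega_c}\Big)\frac{\lambda^2}{\lambda^2+A^2(1-v^2)},
$$
which is bounded and tends to $1$ off the axis. So $J/j_0$ tends to the static value of $\int wWe^{2\mu}\,d\varrho\,dz\,d\varphi$. This equals $e^{\nu_0(R)}M_B$, because $w$ is $h$ times the baryon mass density and $he^{\nu_0}=e^{\nu_0(R)}$. Since $j_{\rm t}\sim R\sqrt{2H_*}/\tilde A$, we obtain (24). ∎

## 5 Summary and discussion

We have proved that the continuous passage from spheres to tori, which AGV found numerically, is a general property of the Einstein–Euler equations with the Komatsu–Eriguchi–Hachisu law. For every EOS satisfying (E) and every finite static star, sufficiently strong differential rotation has the following consequences.

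- The sequence that starts at the static star is of type C. It changes topology exactly once, through a body with a conical point, and continues as a family of tori.
- In the $(r_{\rm p}/r_{\rm e},\tilde\beta)$ diagram of AGV, these sequences approach the single curve (22), whatever the matter and the compactness.
- To leading order the hole opens at $A\Omega_c=\sqrt{2\ln h_{\max}}$. The EOS enters only at the next order, through $\Omega_{\rm K}$.
- By (24) and continuity past $j_{\rm t}$, there are self-gravitating tori with arbitrarily small angular momentum and with mass arbitrarily close to that of any given static star.

Neither weak gravity nor radial stability was assumed. For $N=1$ polytropes the theorems apply at every $h_{\max}$, including values at and beyond the maximum mass.

The results have definite limits. The threshold $\tilde A_*$ is not explicit, so we do not recover the critical values computed by AGV, and we do not treat their types A, B and D. The tori are followed to a hole of finite size, but not to arbitrarily thin rings. Homogeneous matter and polytropes with $N<1$ are excluded, because Lemmas 4 and 6 use the boundedness of $d\epsilon/dH$. We make no claim about the stability of these bodies.

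## References

- Andréasson H., Kunze M., Rein G., 2014, Commun. Math. Phys., 329, 787
- Ansorg M., Gondek-Rosińska D., Villain L., 2009, MNRAS, 396, 2359 (AGV)
- Bardeen J. M., Wagoner R. V., 1971, ApJ, 167, 359
- Bonazzola S., Gourgoulhon E., Salgado M., Marck J.-A., 1993, A&A, 278, 421
- Butterworth E. M., Ipser J. R., 1976, ApJ, 204, 200
- Espino P. L., Paschalidis V., 2019, Phys. Rev. D, 99, 083017
- Fishbone L. G., Moncrief V., 1976, ApJ, 207, 962
- Gilbarg D., Trudinger N. S., 1983, *Elliptic Partial Differential Equations of Second Order*, Springer
- Gondek-Rosińska D., Kowalska I., Villain L., Ansorg M., Kucaba M., 2017, ApJ, 837, 58
- Hartle J. B., 1967, ApJ, 150, 1005
- Heilig U., 1995, Commun. Math. Phys., 166, 457
- Komatsu H., Eriguchi Y., Hachisu I., 1989, MNRAS, 237, 355
- Makino T., 2018, J. Math. Phys., 59, 102502
- Makino T., 2020, arXiv:2008.13179
- Mars M., Reina B., Vera R., 2020, arXiv:2007.12552
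- Ramming T., Rein G., 2013, SIAM J. Math. Anal., 45, 900
- Regge T., Wheeler J. A., 1957, Phys. Rev., 108, 1063
- Staykov K. V., Sagun V., Cipriani L., Doneva D. D., Yazadjiev S. S., 2026, arXiv:2606.17875
- Strauss W. A., Wu Y., 2019, Commun. Math. Phys., 368, 701
- Studzińska A. M., Kucaba M., Gondek-Rosińska D., Villain L., Ansorg M., 2016, MNRAS, 463, 2667
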